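\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\dz}{\partial_z}
\newcommand{\dzb}{\partial_{\bar z}}
\newcommand{\bA}{{\bf A}}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Large and rough data in an elliptic gauge]{Einstein equations under $\mathbb U(1)$ symmetry in an elliptic gauge: large and rough data}
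\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and uniqueness for the Einstein--null dust system under $\mathbb U(1)$ symmetry in an elliptic gauge, assuming neither smallness nor polarization. The theorem covers maximal, asymptotically conical data with compactly supported matter and any deficit angle less than $2\pi$, and we parametrize these data. In vacuum, we construct solutions from data in $H^s$ for every $s>\frac43$. For $s>\frac32$ we also prove uniqueness, continuous dependence and a blow-up criterion. Earlier general theorems required small data in $H^3$ in this gauge, or $s>\frac74$ in wave coordinates. The main tool at low regularity is a bound on the concentration of waves in small balls, for coefficients that are Lipschitz in space and have no regularity in time.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Einstein equations on $\R^{3+1}$ with a translational Killing field, in vacuum or coupled to finitely many families of null dust. The symmetry reduces them to a system for a metric $g$ on $\R^{2+1}$ and a wave map $U$ into the hyperbolic plane. We use the elliptic gauge, in which the time slices are maximal and conformally flat. The closest earlier results are the following.
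\begin{itemize}
\item Huneau and Luk \cite{HL} solved the polarized problem with dust. They assume $U\in H^4$, with $\rd U$ and the dust amplitudes small in $L^\infty$.
\item Touati \cite{To} solved the unpolarized vacuum problem for $U\in H^3$ with $\rd U$ small in $L^4$. He showed that his solutions continue until the $H^2$ norm blows up or the smallness is lost, and left well-posedness in $H^2$ open. The later work \cite{HL2} also takes place in the small data regime.
\item Outside this gauge, the theorem of Smith and Tataru \cite{ST} gives well-posedness in $H^s$ for $s>\frac74$; see the introduction of \cite{LV}. Luk and Van de Moortel \cite{LV} constructed small polarized solutions with interacting impulsive waves, whose data just fail to be in $H^{3/2}$.
\end{itemize}
Our results, stated in Section~\ref{sec.main}, go beyond these in two directions.
\begin{itemize}
\item (Large data) We remove the smallness assumption. The only restriction on size is that the deficit angle be less than $2\pi$. For larger angles the initial slice is incomplete.
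\item (Rough data) In vacuum we obtain existence for $s>\frac43$ and well-posedness for $s>\frac32$. A regular solution continues for as long as one $H^s$ norm with $s>\frac43$ stays bounded. The scaling exponent is $s=1$.
\end{itemize}

For large data, the starting point is that the lapse operator is the linearization of the Hamiltonian constraint and has a nonnegative potential. The maximum principle can therefore take the place of smallness, and we determine the whole metric from elliptic equations at each time. This was avoided in \cite{HL} because the iterates need not have zero total momentum. We subtract the momentum from the source, and prove afterwards that it obeys a homogeneous linear ODE. The strategy of solving the constraints on every slice, coupled to finitely many ODEs, comes from the case of compact slices \cite{Mo,CBM}, where no smallness is needed. Our construction of large data uses the classical variational method for prescribed curvature \cite{KW,Mc2}. Small data were constructed in \cite{Hu,HL}.

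For rough data, we pass to the Coulomb frame, as is customary for wave maps \cite{SS,Kr}. Then $\rd U$ solves a system of Dirac type whose lower order coefficients behave like $\nabla^{-1}(\rd U)^2$. These are in $L^1_tL^\infty_x$ if the largest energy in a ball of radius $\ell$ is $O(\ell^{1+\ep})$ on average in time. Sobolev embedding gives this for $s>\frac32$, and Proposition~\ref{prp.conc} gives it for $s>\frac43$. That proposition is a relative of the improved Strichartz estimates of Klainerman and Tataru \cite{KT}. Bahouri and Chemin \cite{BC} used such estimates for a model equation with an elliptically determined metric. (A master's thesis of Huneau on a model problem is also cited in \cite{LV}; we have not seen it.) Our proof uses the wave packet transform and the subdivision of time from \cite{Ta,Sm}; see also \cite{KST}. It requires no time regularity of the coefficients. This matters, since we have no bound on the time derivative of the lapse.

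The paper has the following structure.
\begin{itemize}
\item \textbf{Sections~\ref{sec.not}--\ref{sec.gauge}} fix the notation, the equations and the gauge. \textbf{Section~\ref{sec.main}} states the results.
\item \textbf{Section~\ref{sec.red}} sets up a reduced system. \textbf{Section~\ref{sec.ell}} treats its elliptic part and the constraints, and \textbf{Section~\ref{sec.it}} solves it.
\item \textbf{Section~\ref{sec.ein}} recovers the Einstein equations. \textbf{Section~\ref{sec.low}} treats rough data.
\item \textbf{Appendix~\ref{app.w}} concerns weighted spaces, and \textbf{Appendix~\ref{app.c}} proves Proposition~\ref{prp.conc}.
\end{itemize}

\section{Notations and function spaces}\label{sec.not}

\textbf{Operators.} The indices $j,l$ run over $1,2$ and are summed when repeated. The operators $\nabla,\dv,\Delta$ are Euclidean. We write $z=x^1+ix^2$, $\la x\ra=(1+|x|^2)^{1/2}$, $B_R=B(0,R)$ and $G=\frac1{2\pi}\log|x|$. We fix $\zeta\in C_c^\infty(B_1)$ with $\zeta\ge0$ and $\int\zeta=1$.

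\textbf{Sobolev spaces.} Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood--Paley projections, and set $\|f\|_{H^r}^2=\sum\lambda^{2r}\|P_\lambda f\|_{L^2}^2$. We use freely the embedding $H^{1/3}\subset L^3$, its dual $L^{3/2}\subset H^{-1/3}$, and the product rule
\begin{equation}\label{prod}
H^{r_1}\cdot H^{r_2}\subset H^r\quad\text{if }r_1+r_2>0,\quad r\le\min(r_1,r_2),\quad r\le r_1+r_2-1,
\end{equation}
where the last inequality must be strict if $\max(r_1,r_2)=1$.

\textbf{Weighted spaces.} The space $\cO^r_\nu$ consists of functions of size $|x|^\nu$ with $r$ derivatives:
$$\|f\|_{\cO^r_\nu}=\|f\|_{H^r(B_2)}+\sup_{\Lambda\ge1}\Lambda^{-\nu}\|f(\Lambda\,\cdot)\|_{H^r(\{1<|x|<4\})}.$$
The rule \eqref{prod} holds in these spaces, with the weights added. The inclusion $\cO^r_\nu\subset\cO^{r'}_{\nu'}$ is compact if $r'<r$ and $\nu'>\nu$. For $r>-1$ and a small parameter $\eta\in(0,1)$, put
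$$X^r=\R\log\la x\ra\oplus\R\oplus\cO^{r+2}_{-\eta},\qquad \cZ^r=\cO^{r+1}_{-2}\times X^r\times X^r\times\cO^{r+2}_{1-\eta}.$$

\section{The Einstein--null dust system under $\mathbb U(1)$ symmetry}

Let $U=(\phi,\varpi)$ take values in the plane with metric $\la\cdot,\cdot\ra=d\phi^2+\frac14e^{-4\phi}d\varpi^2$, and let $\Gamma$ denote the Christoffel symbols of this metric. Let $\mathcal A$ be a finite set. The system under study is (see \cite{Mo,HL,HL2})
\begin{equation}\label{sys}
\left\{\begin{array}{l}
R_{\mu\nu}(g)=2\la\rd_\mu U,\rd_\nu U\ra+\sum_{\bA\in\mathcal A}F_\bA^2\,\rd_\mu u_\bA\rd_\nu u_\bA,\\[2pt]
\Box_gU+g^{\mu\nu}\Gamma(\rd_\mu U,\rd_\nu U)=0,\\[2pt]
2g^{\mu\nu}\rd_\mu u_\bA\rd_\nu F_\bA+(\Box_gu_\bA)F_\bA=0,\qquad g^{\mu\nu}\rd_\mu u_\bA\rd_\nu u_\bA=0.
\end{array}\right.
\end{equation}
The polarized case is $\varpi=0$, and the vacuum case is $\mathcal A=\emptyset$. The last two lines imply that the stress-energy tensor
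$$\mathbf T=2\la dU,dU\ra-g\,g^{\mu\nu}\la\rd_\mu U,\rd_\nu U\ra+\sum F_\bA^2\,du_\bA\otimes du_\bA$$
is divergence free, for any metric $g$.

\section{Elliptic gauge}\label{sec.gauge}

We write
$$g=-N^2dt^2+e^{2\gamma}\delta_{jl}(dx^j+\beta^jdt)(dx^l+\beta^ldt),$$
$$e_0=\rd_t-\beta\cdot\nabla,\quad q=Ne^{-2\gamma},\quad c=Ne^{-\gamma},\quad b=\beta^1+i\beta^2.$$
Let $H$ be the traceless part of the second fundamental form of the slices, and let $h=H_{11}-iH_{12}$. The mean curvature is $-2w/N$, where $w=e_0\gamma-\frac12\dv\beta$. The gauge condition is $w=0$.

We take $e_0u_\bA>0$ and use the matter variables
$$\dot U=q^{-1}e_0U,\qquad p_\bA=\nabla u_\bA,\qquad f_\bA=e^{\gamma/2}|p_\bA|^{1/2}F_\bA.$$
With $v_\bA=-\beta-cp_\bA/|p_\bA|$, the matter equations read, whether or not $w=0$,
\begin{gather}
\rd_tU=\beta\cdot\nabla U+q\dot U,\qquad \rd_t\dot U=\dv(N\nabla U+\beta\dot U)+N\Gamma(\rd_lU,\rd_lU)-q\Gamma(\dot U,\dot U),\label{wm}\\
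(\rd_t+v_\bA\cdot\nabla)p_\bA=(p_\bA)_l\nabla\beta^l+|p_\bA|\nabla c,\qquad(\rd_t+v_\bA\cdot\nabla)f_\bA=-\tfrac12f_\bA\dv v_\bA.\label{dust}
\end{gather}
The following quantities do not involve the metric:
$$J=2\la\dot U,\nabla U\ra+\sum f_\bA^2p_\bA,\quad \mathsf j=J_1-iJ_2,\quad a_0=\la\rd_lU,\rd_lU\ra,\quad a_1=\sum f_\bA^2|p_\bA|,\quad a_2=\la\dot U,\dot U\ra.$$
Let $n=e_0/N$, $S_{jl}=\mathbf T(\rd_j,\rd_l)$ and $\hat S=\frac12(S_{11}-S_{22})-iS_{12}$. Then $J_l=e^{2\gamma}\mathbf T(n,\rd_l)$, and
$$E:=e^{2\gamma}\mathbf T(n,n)=a_0+a_1e^{-\gamma}+a_2e^{-2\gamma},\qquad \tr S:=S_{ll}=a_1e^{-\gamma}+2a_2e^{-2\gamma}.$$
Set $V=\tr S+2e^{-2\gamma}|h|^2$. By the curvature formulas in \cite[Appendix~B]{HL}, the first line of \eqref{sys} and the gauge condition are equivalent to
\begin{gather}
2\dzb h=-\mathsf j,\qquad \Delta\gamma+E+e^{-2\gamma}|h|^2=0,\label{con}\\
\Delta N=VN,\qquad\dzb b=q\bar h,\label{ls}\\
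w=0,\qquad Z:=e_0h-2h\dz b+2\dz^2N-4\dz\gamma\,\dz N+N\hat S=0.\label{ev}
\end{gather}
The equations \eqref{con} are the constraints. We remove the freedom to reparametrize $t$ and to translate each slice by imposing
\begin{equation}\label{norm}
\int\zeta N=1,\qquad\int\zeta b=0.
\end{equation}
In \cite{HL,To} this freedom is fixed at infinity. That choice is unsuitable here, because we have no sign for the constant term of $N$ and our estimates allow $\beta$ to grow.

\section{Main results}\label{sec.main}

\subsection{Initial data}

\begin{df}\label{df.data}
Let $s>\frac43$ and $R\ge1$. If $\mathcal A\ne\emptyset$, assume that $s=k+1$ for an integer $k\ge2$. A \textbf{free data set of class $s$} consists of
\begin{enumerate}
\item $(U,\dot U)\in H^s\times H^{s-1}$ and $f_\bA\in H^k$, supported in $\bar B_R$,
\item $u_\bA\in H^{k+2}(B_{4R})$ with $\inf|\nabla u_\bA|>0$,
\end{enumerate}
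such that $\int J=0$. An \textbf{admissible data set} is a free data set together with a solution $(h,\gamma)\in\cO^{2/3}_{-2}\times X^{-1/3}$ of \eqref{con}, for some $\eta$, such that
$$\gamma=-\alpha\log|x|+\gamma_\infty+o(1)\quad\text{with }\alpha<1.$$
With $m=\int\zeta\gamma$, its \textbf{size in class $s$} is
$$\|U\|_{H^s}+\|\dot U\|_{H^{s-1}}+|m|+\frac1{1-\alpha}+\Big(\sum\|f_\bA\|_{H^k}^2\Big)^{1/2}+\sup_\bA\Big(\|p_\bA\|_{H^{k+1}(B_{4R})}+\frac1{\inf|p_\bA|}\Big).$$
\end{df}

The deficit angle is $2\pi\alpha$. We always take $\eta<1-\alpha$. The condition $\int J=0$ is forced by the decay of $h$ and also appears in \cite{HL,To}. If only $\nabla U$ is compactly supported, an isometry of the target makes $U$ compactly supported.

\begin{thm}[Constraints]\label{thm.con}
A free data set extends to an admissible one if and only if $\alpha_0:=\frac1{2\pi}\int a_0<1$. Suppose this holds. If $a_1+a_2\not\equiv0$, there is exactly one extension for each $\alpha\in(\alpha_0,1)$, and there are no others. If $a_1+a_2\equiv0$, then $\alpha=\alpha_0$ and $\gamma$ is unique up to an additive constant.
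\end{thm}

\subsection{Local well-posedness}

\begin{df}
A \textbf{solution of class $s$} on $[0,T]$ is a distributional solution of \eqref{wm}--\eqref{norm} with the following properties. The matter variables are continuous in time in the spaces of Definition~\ref{df.data}, and $U,\dot U,f_\bA$ are supported in a fixed ball. Moreover $(h,\gamma,N,b)\in C([0,T];\cZ^{-1/3})$, $N>0$ and $\alpha<1$. If there is dust, the ball is $B_{2R}$, and $u_\bA$ is only required to be defined and to solve the eikonal equation there.
\end{df}

Away from the support of $f_\bA$, the function $u_\bA$ has no effect on the other unknowns. The quantities $\alpha$ and $\gamma_\infty$ are conserved, because $\rd_t\gamma=\beta\cdot\nabla\gamma+\frac12\dv\beta$ decays at infinity.

\begin{thm}[Large data]\label{thm.large}
Let $k\ge2$ be an integer. Every admissible data set of size at most $M$ in class $k+1$ has a solution of class $k+1$ on $[0,T]$, where $T=T(k,R,M)>0$. The metric satisfies
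$$(h,\gamma,N,b)\in C([0,T];\cZ^k)\cap C^1([0,T];\cZ^{k-1}).$$
The solution determines $u_\bA$ near the support of $f_\bA$, and is otherwise unique.
\end{thm}

\begin{thm}[Rough data]\label{thm.rough}
Let $\mathcal A=\emptyset$ and $\frac43<s_0\le s$.
\begin{enumerate}
\item Every admissible data set of class $s$ whose size in class $s_0$ is at most $M$ has a solution of class $s$ on $[0,T]$, where $T=T(s_0,R,M)>0$.
\item If $s>\frac32$, the solution is unique. On the set of data in (1), the map from $(U,\dot U,m)|_{t=0}\in H^s\times H^{s-1}\times\R$ to $(U,\dot U)\in C([0,T];H^s\times H^{s-1})$ is continuous.
\item If $s>\frac32$ and the maximal time of existence $T_*$ is finite, then
$$\limsup_{t\to T_*}\big(\|U(t)\|_{H^{s_0}}+\|\dot U(t)\|_{H^{s_0-1}}\big)=\infty.$$
\end{enumerate}
\end{thm}

Since $BV\cap L^\infty\subset H^\sigma$ for all $\sigma<\frac12$, part (1) has the following consequence.

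\begin{cor}
Vacuum admissible data with $\nabla U,\dot U\in BV\cap L^\infty$ have a local solution. This includes any finite number of impulsive waves, polarized or not, with no smallness or transversality condition.
\end{cor}

\begin{rk}
For their small data, Luk and Van de Moortel \cite{LV} also prove a Lipschitz bound and locate the singularities. We obtain neither. We do not prove uniqueness for $\frac43<s\le\frac32$, and we do not claim that $\frac43$ is optimal. The cylindrical case $\alpha=1$ is not treated.
\end{rk}

\section{The reduced system}\label{sec.red}

Call $\cS=(\mathsf j,a_0,a_1,a_2,m)$ an \textbf{input}. Its first four components are supported in a fixed ball, which we take to be $\bar B_{2R}$, and $m$ is a real number. Norms of $\cS$ include $|m|$. The elliptic part of the reduced system is
\begin{gather}
2\dzb h=-\mathsf j+\mathcal P\zeta,\qquad\mathcal P:=\int\mathsf j,\label{r1}\\
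\Delta\gamma+a_0+a_1e^{-\gamma}+(a_2+|h|^2)e^{-2\gamma}=0,\qquad\int\zeta\gamma=m,\label{r2}
\end{gather}
together with \eqref{ls} and \eqref{norm}. The evolution part consists of \eqref{wm}, \eqref{dust} and
\begin{equation}\label{r3}
\frac{dm}{dt}=\int\zeta\Big(\beta\cdot\nabla\gamma+\frac12\dv\beta\Big).
\end{equation}
Every solution of the Einstein equations in our gauge solves the reduced system, with $\mathcal P=0$.

\section{The elliptic equations and the constraints}\label{sec.ell}

\begin{lm}\label{lm.V}
Let $r>-1$ and $0\le V\in\cO^r_{-2-2\eta}\cap L^{3/2}_{loc}$. A solution $y\in X^r$ of $\Delta y=Vy$ vanishes everywhere or nowhere, and it is constant if it is bounded. The map $y\mapsto(\Delta y-Vy,\int\zeta y)$ is an isomorphism from $X^r$ to $\cO^r_{-2-\eta}\times\R$.
\end{lm}

\begin{proof}
Write $y=\nu\log|x|+O(1)$, where we may assume $\nu\ge0$. If $\nu=0$, then $|y|$ is bounded and subharmonic, hence constant. If $\nu>0$, the open set $\{y<0\}$ is bounded and $y$ is superharmonic on it, so it is empty. Harnack's inequality, which holds for potentials in $L^p_{loc}$ with $p>1$ \cite{AS}, then gives $y>0$.

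In particular the map is injective. Multiplication by $V$ is compact from $X^r$ to $\cO^r_{-2-\eta}$, so Lemma~\ref{lm.w} and the Fredholm alternative give surjectivity.
\end{proof}

Let $\cK(M)$ be the set of inputs with $a_0,a_1,a_2\ge0$ and $\|\cS\|_{L^{3/2}}\le M$ for which \eqref{r1}--\eqref{r2} has a solution $\gamma\in X^{-1/3}$ with $\alpha\le1-1/M$.

\begin{prp}\label{prp.ell}
Let $\eta<1/M$ and $r>-1$.
\begin{enumerate}
\item For $\cS\in\cK(M)$, the elliptic part of the reduced system has a unique solution $\Theta(\cS)=(h,\gamma,N,b)$ with $\alpha<1$. On each ball, $N$ is bounded below by a positive constant independent of $\cS$.
\item For $\cS\in\cK(M)\cap H^r$, the norm $\|\Theta(\cS)\|_{\cZ^r}$ is bounded in terms of $r,\eta,R,M$ and $\|\cS\|_{H^r}$. The map $\Theta$ extends to a smooth $\cZ^r$-valued solution map on an $H^r$-neighborhood of $\cS$.
\item $\cK(M)$ is compact in $H^{-1/2}$. There is $d>0$ such that every input with $a_0,a_1,a_2\ge0$ and $\|\cS\|_{L^{3/2}}\le2M$, within $H^{-1/2}$-distance $d$ of $\cK(M)$, belongs to $\cK(2M)$.
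\end{enumerate}
\end{prp}

\begin{proof}
\textbf{Uniqueness.} Lemma~\ref{lm.w} determines $h$ and bounds it in $\cO^{r+1}_{-2}$. The difference $y$ of two solutions of \eqref{r2} satisfies $\Delta y=\tilde Vy$ and $\int\zeta y=0$, where $\tilde V$ lies between $0$ and the sum of the two potentials $V$. Lemma~\ref{lm.V} gives $y=0$. The same lemma gives a unique $N$, which is positive, and Lemma~\ref{lm.w} gives a unique $b$.

\textbf{Compactness.} Let $\mathcal E=-\Delta\gamma$, so that $\mathcal E\ge0$ and $\int\mathcal E=2\pi\alpha$. We have
$$\gamma(x)=m-\int\Big(G(x-y)-\int\zeta(x')G(x'-y)\,dx'\Big)\mathcal E(y)\,dy.$$
Since $|x-y|\le\la x\ra\la y\ra$, the bracket is at most $\frac1{2\pi}\log\la x\ra+C$. Hence $e^{-\gamma}\le C\la x\ra^\alpha$ on $\cK(M)$. Also $h$ is bounded in $L^6$, and $|h|\le C|x|^{-2}$ outside $B_{3R}$. Thus $\mathcal E$ is bounded in $L^{3/2}(B_{3R})$, and $\mathcal E\le C|x|^{2\alpha-4}$ outside.

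By Lemma~\ref{lm.w}, $\gamma$ is bounded in $X^{-1/3}$, even with a slightly larger $\eta$. A sequence in $\cK(M)$ therefore has a subsequence along which $\cS$ converges weakly in $L^{3/2}$ and strongly in $H^{-1/2}$, while $\gamma$ converges in $X^{-1/2}$. The equation and the bound on $\alpha$ pass to the limit. So $\cK(M)$ is compact.

\textbf{Regularity.} If $\gamma,N\in X^{r'}$ and $\alpha<1-\eta$, then $e^{-2\gamma}$ and $q$ lie in $\cO^{r'+2}_{2-2\eta}$ and depend smoothly on $(\gamma,N)$. If also $\cS\in H^r$, then \eqref{prod} puts $\Delta\gamma$ and $\Delta N$ in $\cO^{\min(r,r'+2)}_{-2-2\eta}$. Applying Lemma~\ref{lm.w} finitely many times gives $\gamma,N\in X^r$. Then $q\bar h\in\cO^{r+1}_{-2\eta}$, so $b\in\cO^{r+2}_{1-\eta}$. This bounds $\|\Theta(\cS)\|_{\cZ^r}$ in terms of $\|\Theta(\cS)\|_{\cZ^{-1/2}}$ and $\|\cS\|_{H^r}$.

\textbf{Smoothness.} By the previous step, \eqref{r2} is a smooth equation for $(\gamma,\cS)\in X^r\times H^r$ with values in $\cO^r_{-2-\eta}\times\R$. Its derivative in $\gamma$ is $y\mapsto(\Delta y-Vy,\int\zeta y)$, which is invertible by Lemma~\ref{lm.V}. The implicit function theorem gives the smooth extension for $\gamma$. The linear equations then give it for $N$ and $b$.

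Finally take $r=-\frac12$ and cover $\cK(M)$ by finitely many neighborhoods. This yields the uniform bound in $\cZ^{-1/2}$, the lower bound for $N$ and the number $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.con}]
The first constraint determines $h$. Integrating the second gives $\alpha\ge\alpha_0$, with equality exactly when $a_1+a_2\equiv0$. In that case $h=0$ and $\gamma+G*a_0$ is constant.

Now assume $a_1+a_2\not\equiv0$ and fix $\alpha\in(\alpha_0,1)$. The difference of two solutions with this $\alpha$ is bounded and solves $\Delta y=\tilde Vy$ with $\tilde V\not\equiv0$. It vanishes by Lemma~\ref{lm.V}.

For existence, let $\kappa=2\pi(\alpha-\alpha_0)$ and $\gamma^\flat=-G*(a_0+\kappa\zeta)$. Put $\tilde a_1=a_1e^{-\gamma^\flat}$ and $\tilde a_2=(a_2+|h|^2)e^{-2\gamma^\flat}$. The constraint for $\gamma=\gamma^\flat+y$ is the Euler--Lagrange equation of
$$I(y)=\int\Big(\frac12|\nabla y|^2+\kappa\zeta y+\tilde a_1e^{-y}+\frac12\tilde a_2e^{-2y}\Big)dx.$$
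Identify the plane with the punctured sphere. Since $\tilde a_2=O(|x|^{2\alpha-4})$ and $\alpha<1$, the measures $\tilde a_1dx$ and $\tilde a_2dx$ have densities in $L^p(\mathbb S^2)$ for some $p>1$.

For every $K>0$, both $e^{-y}$ and $\frac12e^{-2y}$ are at least $\max(0,-Ky-C_K)$. Taking $K$ large and using Poincar\'e's inequality, we get
$$I(y)\ge\frac14\|\nabla y\|_{L^2}^2+\kappa\Big|\int\zeta y\Big|-C.$$
So $I$ has a minimizer in $H^1(\mathbb S^2)$. By Trudinger's inequality, $e^{-y}$ lies in every $L^p(\mathbb S^2)$ with $p<\infty$. Hence the Euler--Lagrange equation holds and $y$ is bounded. Lemma~\ref{lm.w} and Liouville's theorem now give $\gamma\in X^{-1/3}$.
\end{proof}

\section{Solving the reduced system}\label{sec.it}

Consider data as in Theorem~\ref{thm.large}. The initial input lies in $\cK(M')$ for some $M'=M'(R,M)$. For $W=(U,\dot U,(f_\bA,p_\bA)_\bA,m)$ put
$$\|W\|_{(k)}=\|U\|_{H^{k+1}}+\|\dot U\|_{H^k}+\Big(\sum\|f_\bA\|_{H^k}^2\Big)^{1/2}+\sup_\bA\|p_\bA\|_{H^{k+1}(B_{4R})}+|m|.$$
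In the equation for $p_\bA$, we multiply $\beta$ and $c$ by a cutoff that equals $1$ on $B_{2R}$ and is supported in $B_{3R}$. No boundary condition is then needed.

\begin{prp}\label{prp.it}
The reduced system has a solution on $[0,T]$, with $T=T(k,R,M)$, such that $W$ is continuous for $\|\cdot\|_{(k)}$ and $C^1$ for $\|\cdot\|_{(k-1)}$. It is unique in the sense of Theorem~\ref{thm.large}.
\end{prp}

\begin{proof}
\textbf{The iteration.} Let $\mathcal W$ be the set of $W'$ on $[0,T]$ that have the given initial value, satisfy
$$\|W'\|_{(k)}\le M_1,\qquad\|\rd_tW'\|_{(k-1)}\le M_2,$$
and have $U',\dot U',f'_\bA$ supported in $\{|x|\le R+M_2t\}$. If $T$ is small in terms of $M_1$ and $M_2$, these supports lie in $B_{5R/4}$ and $|p'_\bA|\ge1/(2M)$. By Proposition~\ref{prp.ell}(3), the inputs of $W'$ then lie in $\cK(2M')$.

The inputs are bounded in $H^k$ by $C(M_1)$. So $\gamma,N,\beta$ are bounded in $H^{k+2}(B_{4R})$ by $C(M_1)$. The inputs also lie in a compact subset of $L^2$, on which $\Theta$ is Lipschitz with values in $\cZ^0$. In particular $|\rd_t\gamma|\le C(M_1,M_2)$ on $B_{4R}$.

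Define $W$ by solving \eqref{wm}, \eqref{dust} and \eqref{r3} with this metric. The $\Gamma$ terms, the velocities $v_\bA$ and the right sides of \eqref{dust} are evaluated at $W'$. All the equations are then linear.

\textbf{Boundedness.} For \eqref{wm}, use the energy
$$\int|U|^2+\sum_{|\nu|\le k}\int\big(e^{-2\gamma}|\rd^\nu\dot U|^2+|\nabla\rd^\nu U|^2\big),$$
with Euclidean norms. The top order terms cancel because $q=e^{-2\gamma}N$. The commutators and the $\Gamma$ terms are controlled because $k\ge2$.

For \eqref{dust}, the velocity and the first right side are bounded in $H^{k+1}$, and the second right side in $H^k$. No derivative is lost, since every metric coefficient is two derivatives smoother than the input. Altogether, for small $T$,
$$\|W(t)\|_{(k)}\le C_0e^{Ct}(M+Ct),\qquad C_0=C_0(k,R,M),\quad C=C(M_1,M_2).$$
Take $M_1=2C_0(M+1)$. The equations bound $\|\rd_tW\|_{(k-1)}$ and the speed of propagation by $C(M_1)$, and we take $M_2$ larger than this. For small $T$, we get $W\in\mathcal W$.

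\textbf{Convergence.} Let brackets denote differences between two elements of $\mathcal W$, or between their images. The Lipschitz bound for $\Theta$ gives $\|[\gamma,N,\beta]\|_{H^2(B_{4R})}\le C\|[W']\|_{(0)}$, and so $\|[v_\bA]\|_{H^1}\le C\|[W']\|_{(0)}$. The worst source terms in the equations for $[W]$ are
$$[v_\bA]\cdot\nabla p_\bA\ \text{ in }H^1,\qquad[v_\bA]\cdot\nabla f_\bA\ \text{ and }\ f_\bA\dv[v_\bA]\ \text{ in }L^2.$$
They are bounded by \eqref{prod}. The lowest order energy estimates therefore give
\begin{equation}\label{contr}
\|[W](t)\|_{(0)}\le C\int_0^t\|[W']\|_{(0)}.
\end{equation}
The set $\mathcal W$ is complete for $\sup_t\|\cdot\|_{(0)}$, so there is a fixed point for small $T$. Its continuity in the top norm follows from linear theory.

By \eqref{dust}, $\omega=\operatorname{curl}p_\bA$ satisfies $\rd_t\omega+\dv(\omega v_\bA)=0$, and so vanishes. Integrating $\rd_tu_\bA=\beta\cdot p_\bA+c|p_\bA|$ gives an eikonal function on $B_{2R}$ with $\nabla u_\bA=p_\bA$.

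\textbf{Uniqueness.} Let $\xi_\bA$ be a cutoff transported by $v_\bA$, initially equal to $1$ near $\bar B_R$ and supported in $B_{3R/2}$. Its support stays in $B_{2R}$. Compare with a second solution. As long as $\xi_\bA=1$ on the supports of both amplitudes, \eqref{contr} holds with $[W']=[W]$ and with $\xi_\bA[p_\bA]$ in place of $[p_\bA]$. Gr\"onwall's inequality and a continuity argument show that the solutions agree.
\end{proof}

\section{Recovering the Einstein equations}\label{sec.ein}

The next proposition completes the proof of Theorem~\ref{thm.large}.

\begin{prp}
The solution in Proposition~\ref{prp.it} satisfies $\mathcal P=0$, $Z=0$ and $w=0$.
\end{prp}

\begin{proof}
By Proposition~\ref{prp.ell}, $(h,\gamma,N,b)\in C_t\cZ^k\cap C^1_t\cZ^{k-1}$. Hence $Z=O(|x|^{-2})$ and $w\in X^1$. By the second equation of \eqref{ls}, $H$ is the traceless part of the second fundamental form. Define
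$$\mathcal D_0y=\rd_ty-\dv(\beta y),\qquad\mathcal Dy=\mathcal D_0y-y\dz b-\bar y\dz\bar b.$$
The tangential and normal components of $\dv_g\mathbf T=0$ are
\begin{align}
\mathcal D\mathsf j&=2\dzb(N\hat S)+\dz(N\tr S)+2E\dz N-2N\tr S\,\dz\gamma,\label{mom}\\
\mathcal D_0E&=\dv(qJ)+e^{-2\gamma}J\cdot\nabla N+qH\cdot S-w\tr S.\label{en}
\end{align}

\textbf{Vanishing of $\mathcal P$ and $Z$.} From \eqref{r1} and $\dzb b=q\bar h$ we find
$$2\dzb(e_0h-2h\dz b)=-\mathcal D(\mathsf j-\mathcal P\zeta)-2q\dz|h|^2-4|h|^2\dz q.$$
From the equations for $\gamma$ and $N$, and then \eqref{mom}, we find
\begin{align*}
2\dzb\big(2\dz^2N-4\dz\gamma\,\dz N+N\hat S\big)&=\dz\Delta N-2\Delta\gamma\,\dz N-2\dz\gamma\,\Delta N+2\dzb(N\hat S)\\
&=\mathcal D\mathsf j+2q\dz|h|^2+4|h|^2\dz q.
\end{align*}
Adding the two identities gives $2\dzb Z=\mathcal D(\mathcal P\zeta)$. Integration over the plane yields
$$\frac{d\mathcal P}{dt}=\mathcal P\int\zeta\dz b+\bar{\mathcal P}\int\zeta\dz\bar b.$$
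Since $\mathcal P(0)=0$, we have $\mathcal P\equiv0$. Then $Z$ is entire and decays, so $Z=0$.

\textbf{Vanishing of $w$.} Put $Q=e^{-2\gamma}H\cdot(\nabla^2N-2\nabla\gamma\otimes\nabla N)$. The shift equation says that $\rd_j\beta^l+\rd_l\beta^j-\delta_{jl}\dv\beta=2qH_{jl}$, and now $\rd_jH_{jl}=-J_l$. Therefore
\begin{align*}
\mathcal D_0\Delta\gamma&=\Delta w+\rd_j\big(2qH_{jl}\rd_l\gamma+\rd_l(qH_{jl})\big)\\
&=\Delta w+Q-e^{-2\gamma}J\cdot\nabla N-\dv(qJ).
\end{align*}
The equation $Z=0$ gives
$$\mathcal D_0(e^{-2\gamma}|h|^2)=-2e^{-2\gamma}|h|^2w-Q-qH\cdot S.$$
Add these two identities to \eqref{en} and use \eqref{r2}. The result is $\Delta w=Vw$. By \eqref{r3}, $\int\zeta w=0$. Lemma~\ref{lm.V} gives $w=0$.
\end{proof}

\section{Low regularity}\label{sec.low}

From now on $\mathcal A=\emptyset$. Fix $\sigma_0\in(\frac13,\frac12)$ with $\sigma_0\le s_0-1$, and set $\ep=\sigma_0-\frac13$. We measure concentration by the Morrey norm
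$$\|f\|_*=\sup_{x,\ 0<\ell\le1}\ell^{-(1+\ep)/2}\|f\|_{L^2(B(x,\ell))}.$$

\subsection{The Coulomb frame}

Let $\Psi^0=d\phi+\frac i2e^{-2\phi}d\varpi$ and $A^0=-2\operatorname{Im}\Psi^0$. Define
$$\theta=G*\rd_lA^0_l,\qquad\Psi=e^{i\theta}\Psi^0,\qquad A=A^0-d\theta,\qquad D_\mu=\rd_\mu+iA_\mu.$$
Then $D_\mu\Psi_\nu=D_\nu\Psi_\mu$, and the wave map equation is $D_\mu(Ne^{2\gamma}g^{\mu\nu}\Psi_\nu)=0$. Since $\rd_lA_l=0$ and $(dA)_{\mu\nu}=4\operatorname{Im}(\bar\Psi_\mu\Psi_\nu)$, we have
\begin{equation}\label{A}
A_\mu=4\,\rd_lG*\operatorname{Im}(\bar\Psi_l\Psi_\mu),\qquad\mu=t,1,2.
\end{equation}
In terms of $\psi_l=\Psi_l$ and $\dot\psi=q^{-1}\Psi(e_0)$, the equations are
\begin{equation}\label{Y}
D_t\dot\psi=D_l(N\psi_l+\beta^l\dot\psi),\qquad(D_t-\beta^lD_l)\psi_j=D_j(q\dot\psi)+\psi_l\rd_j\beta^l,\qquad D_1\psi_2=D_2\psi_1.
\end{equation}
These computations are also valid for rough solutions. Indeed, $U$ and $\theta$ are continuous and lie in $W^{1,3}_{loc}$ of spacetime, because $\rd_t\theta=A^0_t-A_t$ with $A_t$ given by \eqref{A}.

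Put $\Phi=(e^{-\gamma}\dot\psi,\ \psi_1+i\psi_2,\ e^{-\gamma}\dot\psi,\ \psi_1-i\psi_2)$. Using \eqref{Y} and $w=0$, we obtain
\begin{equation}\label{dirac}
\rd_t\Phi=\mathsf C^l\rd_l\Phi+\mathsf B\Phi,\qquad\mathsf C^l=\beta^l+c\,\mathsf e^l.
\end{equation}
Here $\mathsf e^l\rd_l$ is block diagonal, with blocks
$$\begin{pmatrix}0&\rd_1\mp i\rd_2\\ \rd_1\pm i\rd_2&0\end{pmatrix}.$$
Thus the $\mathsf e^l$ are Hermitian and $(\mathsf e^l\xi_l)^2=|\xi|^2$. The entries of $\mathsf B$ are linear combinations of the components of $\nabla\beta$, $\nabla c$, $e^{-\gamma}\nabla N$, $A_t$, $\beta A_l$ and $cA_l$. As $\Phi$ is supported in $\bar B_{2R}$, we may cut off $\beta$, $c-1$ and $\mathsf B$ so that they vanish outside $B_{3R}$.

\begin{lm}\label{lm.eq}
Let the input lie in $\cK(M')$, and let $\sigma>\frac13$. A bound for one of $\|\Phi\|_{H^\sigma}$ and $\|U\|_{H^{\sigma+1}}+\|\dot U\|_{H^\sigma}$ implies a bound for the other. If moreover $\sigma>\frac12$, it implies a bound for $\nabla\mathsf C$ and $\mathsf B$ in $H^{\sigma+1/2}$.
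\end{lm}

\begin{proof}
One passes between $\Phi$ and $(\nabla U,\dot U)$ by multiplying by $e^{\pm i\theta}$, $e^{\pm2\phi}$ and $e^{\pm\gamma}$. The bound on the input controls these factors in $W^{1,3}_{loc}$, which multiplies $H^\sigma$ for $0\le\sigma\le1$. If $(\nabla U,\dot U)$ is bounded in $H^{\sigma'}$, the factors are bounded in $H^{\sigma'+1}_{loc}$. Induction then treats $\sigma>1$.

For $\sigma>\frac12$, the rule \eqref{prod} bounds the input and $dA$ in $H^{\sigma-1/2}$. Now apply Proposition~\ref{prp.ell} and \eqref{A}.
\end{proof}

\subsection{Linear estimates}

Write $\tn\Phi_\sigma^2=\sum\lambda^{2\sigma}\sup_t\|P_\lambda\Phi\|_{L^2}^2$. We recall two standard facts about systems $\rd_t\Phi=\mathsf C^l\rd_l\Phi+\mathsf B\Phi+\mathsf F$ with bounded Hermitian $\mathsf C^l$. Both follow from the commutator estimate \cite[Lemma~2.100]{BCD} and the $L^2$ energy inequality for $P_\lambda\Phi$.

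First, let $0<\sigma<1$ and $\mathsf F=0$. Then $\mathsf F_\lambda:=(\rd_t-\mathsf C^l\rd_l)P_\lambda\Phi$ satisfies
\begin{gather}
\Big(\sum\lambda^{2\sigma}\|\mathsf F_\lambda\|_{L^2}^2\Big)^{1/2}\ls\mathsf N_\sigma:=\|\nabla\mathsf C\|_{L^\infty}\|\Phi\|_{H^\sigma}+\|\mathsf B\Phi\|_{H^\sigma},\label{L0}\\
\tn\Phi_\sigma\le\|\Phi(0)\|_{H^\sigma}+C\int\mathsf N_\sigma\,dt.\label{L1}
\end{gather}
Second, if $\nabla\mathsf C$ and $\mathsf B$ are bounded in $H^r$ with $r>1$, then on bounded time intervals
\begin{equation}\label{L2}
\tn\Phi_\sigma\le C\big(\|\Phi(0)\|_{H^\sigma}+\|\mathsf F\|_{L^1H^\sigma}\big),\qquad-1<\sigma\le r.
\end{equation}
The dispersive estimate we need is the following. It is proved in Appendix~\ref{app.c}.

\begin{prp}\label{prp.conc}
Let $T\le1$, $|\beta|\le K$, $K^{-1}\le c\le K$ and $\int_0^T\|\nabla(\beta,c)\|_{L^\infty}dt\le1$. Let $\lambda\ge2$. Suppose that $u$ has spatial frequencies in $\lambda/2\le|\xi|\le2\lambda$ and solves $\rd_tu=(\beta^l+c\,\mathsf e^l)\rd_lu+\mathsf F$. Then
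$$\int_0^T\sup_{x,\ \ell>0}\frac1\ell\|u(t)\|_{L^2(B(x,\ell))}^2dt\le C(K)\lambda^{2/3}\log\lambda\,\big(\|u\|_{L^\infty L^2}+\|\mathsf F\|_{L^1L^2}\big)^2.$$
\end{prp}

For $\ell\ge1/\lambda$ we have $\ell^{-(1+\ep)/2}\le\lambda^{\ep/2}\ell^{-1/2}$. For smaller $\ell$ we use the local Bernstein inequality $\|u\|_{L^\infty}\ls\lambda\sup_x\|u\|_{L^2(B(x,1/\lambda))}$. The proposition therefore gives
\begin{equation}\label{conc}
\big\|\,\|u\|_*\big\|_{L^2_t}\ls\lambda^{\frac13+\frac{3\ep}4}\big(\|u\|_{L^\infty L^2}+\|\mathsf F\|_{L^1L^2}\big).
\end{equation}

\subsection{Estimates for the coefficients}

\begin{lm}\label{lm.prod}
For $\sigma>0$,
\begin{align*}
\|f_1f_2\|_{H^{\sigma-1/2}}&\ls\|f_1\|_*\|f_2\|_{H^\sigma}+\|f_2\|_*\|f_1\|_{H^\sigma},\\
\|f_1f_2\|_{H^\sigma}&\ls\|f_1\|_{L^\infty}\|f_2\|_{H^\sigma}+\|f_2\|_*\|f_1\|_{H^{\sigma+1/2}}.
\end{align*}
\end{lm}

\begin{proof}
Tile the plane by squares $Q$ of side $1/\lambda$. If $y$ has frequencies $\ls\lambda$, then $\sum_Q\sup_Q|y|^2\ls\lambda^2\|y\|_{L^2}^2$. Hence $\|fy\|_{L^2}\ls\lambda^{1/2}\|f\|_*\|y\|_{L^2}$. By duality, $\|P_\lambda(fy)\|_{L^2}\ls\lambda^{1/2}\|f\|_*\|y\|_{L^2}$ for every $y\in L^2$. Now write
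$$P_\lambda(f_1f_2)=\sum_{\mu\gtrsim\lambda}P_\lambda\big(P_{\le\mu}f_1\,P_\mu f_2+P_\mu f_1\,P_{<\mu}f_2\big).$$
The projections are bounded for $\|\cdot\|_*$. For the first inequality, apply the dual bound to both terms. For the second, put $P_{\le\mu}f_1$ in $L^\infty$ and apply the direct bound to the other term. The sums converge because $\sigma>0$.
\end{proof}

\begin{lm}\label{lm.coef}
Let the input lie in $\cK(M')$, and let $\frac13<\sigma\le\frac56$. Then, with $C=C(\sigma,\ep,R,M')$,
\begin{gather*}
\|\nabla\mathsf C\|_{L^\infty}+\|\mathsf B\|_{L^\infty}+\|\rd_t\gamma\|_{L^\infty(B_{2R})}\le C(1+\|\Phi\|_*^2),\\
\mathsf N_\sigma\le C(1+\|\Phi\|_*^2)(1+\|\Phi\|_{H^\sigma}).
\end{gather*}
\end{lm}

\begin{proof}
All norms are taken on a finite nested family of balls containing $B_{3R}$. By Proposition~\ref{prp.ell}, $\gamma,N,b$ are bounded in $H^{5/3}\subset C^{2/3}$ and $h$ is bounded in $H^{2/3}$. So $|h|^2$ is bounded in $H^{1/3}\subset L^3$.

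Each of $\Delta\gamma$, $\Delta N$, $\dzb h$ and $dA$ is a sum of quadratic terms in $\Phi$ and multiples of $|h|^2$, with coefficients that are smooth functions of $(\gamma,N,b)$. The integral of its absolute value over a ball of radius $\ell\le1$ is therefore at most $C(1+\|\Phi\|_*^2)\ell^{1+\ep}$. By Morrey's estimate for the kernel $\nabla G$, the functions $\nabla\gamma,\nabla N,h,A$ are bounded in $C^\ep$ by $C(1+\|\Phi\|_*^2)$. The Schauder estimate for $\dzb b=q\bar h$ gives the same for $\nabla b$. Together with $w=0$, this proves the first inequality.

By Lemma~\ref{lm.prod}, and since $\sigma-\frac12\le\frac13$, the same four expressions are bounded in $H^{\sigma-1/2}$ by
$$C(1+\|\Phi\|_*)(1+\|\Phi\|_{H^\sigma}).$$
Elliptic regularity gives this bound in $H^{\sigma+1/2}$ for $\nabla\gamma,\nabla N,h,A$, and then for $\nabla b$. It also holds for $\mathsf B$, because $H^{5/3}$ multiplies $H^{\sigma+1/2}$. The second inequality of Lemma~\ref{lm.prod} now bounds $\|\mathsf B\Phi\|_{H^\sigma}$ as claimed.
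\end{proof}

\subsection{The time of existence}

\begin{prp}\label{prp.apriori}
Consider admissible data with smooth $(U,\dot U)$ and of size at most $M$ in class $s_0$. The solution exists, and is of every class, on $[0,T]$ with $T=T(s_0,R,M)$. Its inputs lie in $\cK(M')$ with $M'=M'(s_0,R,M)$. For each $s\ge s_0$, the norm $\tn\Phi_{s-1}$ is bounded in terms of $s,s_0,R$ and the size of the data in class $s$.
\end{prp}

\begin{proof}
Take the maximal solution of class $k+1$ given by Theorem~\ref{thm.large}, for any large $k$. By Lemma~\ref{lm.eq}, $\|\Phi(0)\|_{H^{\sigma_0}}\le M_0$ for some $M_0=M_0(s_0,R,M)$.

\textbf{Bootstrap assumptions.} Suppose that on $[0,T']\subset[0,T]$ the support lies in $\bar B_{2R}$ and
$$\|\Phi\|_{H^{\sigma_0}}\le M_0+1,\qquad\|\gamma-\gamma(0)\|_{L^\infty(B_{2R})}\le1,\qquad\int_0^{T'}(1+\|\Phi\|_*^2)\,dt\le\kappa.$$
Since $\alpha$ is conserved, the inputs lie in a set $\cK(M')$ that does not depend on $\kappa$. Neither do the constants $C$ below.

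\textbf{Improving them.} By Lemma~\ref{lm.coef} and \eqref{L1},
$$\tn\Phi_{\sigma_0}\le M_0+C\kappa,\qquad\|\gamma-\gamma(0)\|_{L^\infty(B_{2R})}+\int_0^{T'}\big(\|\nabla(\beta,c)\|_{L^\infty}+\mathsf N_{\sigma_0}\big)dt\le C\kappa.$$
Fix $\kappa$ so that $C\kappa\le\frac12$. The speed of propagation is at most $C$, so the support lies in $\bar B_{R+CT}$.

Proposition~\ref{prp.conc} now applies to each $P_\lambda\Phi$. By \eqref{L0} and \eqref{conc}, $\big\|\,\|P_\lambda\Phi\|_*\big\|_{L^2_t}\le C\lambda^{-\ep/4}$. Bernstein's inequality also gives $\|P_\lambda\Phi\|_*\le C\lambda$. Hence, for every $\Lambda\ge2$,
$$\big\|\,\|\Phi\|_*\big\|_{L^2_t}\le CT^{1/2}\Lambda+C\Lambda^{-\ep/4}.$$
Choose $\Lambda$ large and then $T$ small. The last bootstrap assumption improves to $\kappa/2$, and the others improve as well. They therefore hold on the part of $[0,T]$ where the solution exists.

\textbf{Higher regularity.} For $\sigma\le\frac56$, Lemma~\ref{lm.coef}, \eqref{L1} and Gr\"onwall's inequality bound $\tn\Phi_\sigma$ in terms of the data. For $\sigma>\frac12$, Lemma~\ref{lm.eq} and \eqref{L2} show that a bound in $H^\sigma$ propagates any further regularity of the data up to $H^{\sigma+1/2}$. Finitely many steps reach any given exponent. In particular the size in class $k+1$ stays bounded, and Theorem~\ref{thm.large} continues the solution to time $T$.
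\end{proof}

\subsection{Proof of Theorem~\ref{thm.rough}}

Write $\sigma=s-1$.

\begin{proof}[Existence]
Mollify $(U,\dot U)$ to get $(U_n,\dot U_n)$. If $U\equiv0$, the condition $\int J=0$ still holds. Otherwise the Gram matrix $\int\la\rd_jU,\rd_lU\ra$ is invertible, since $U$ has compact support. We then restore $\int J=0$ by subtracting $c_n^l\rd_lU_n$ from $\dot U_n$, with constants $c_n^l\to0$. Keep $m$ fixed. By Proposition~\ref{prp.ell}, these data are admissible for large $n$, and $\alpha_n\to\alpha$.

Proposition~\ref{prp.apriori} gives solutions on a common interval $[0,T]$, with $\tn{\Phi_n}_\sigma$ bounded. The equations bound $\rd_tU_n$ in $L^2$, $\rd_t\dot U_n$ in $H^{-1}$, and $dm_n/dt$. Along a subsequence, $m_n$ therefore converges uniformly, and $(U_n,\dot U_n)$ converges in $C_t(H^{s'}\times H^{s'-1})$ for all $s'<s$. The inputs converge in $C_tL^{3/2}$, so the metrics converge in $C_t\cZ^{-1/3}$. This suffices to pass to the limit in \eqref{wm}--\eqref{norm}.

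Fatou's lemma gives $\tn\Phi_\sigma<\infty$, and hence $\Phi\in C_tH^\sigma$. The factors in the proof of Lemma~\ref{lm.eq} are continuous in time with values in $H^{s'}_{loc}$. So $(U,\dot U)\in C_t(H^s\times H^{s-1})$.
\end{proof}

\begin{proof}[Uniqueness]
We may assume $\frac12<\sigma<1$. It suffices to show that two solutions which agree at a time $t_0$ agree shortly afterwards. Enlarge $R$ to contain both supports. Let $Y=(\dot\psi,\psi_1,\psi_2)$, denote the second solution by primes and differences by brackets, and put
$$d(t)=\|[Y]\|_{H^{-1/2}}+|[m]|.$$
The functions $\mathsf j,a_0,a_2$ are quadratic in $Y$ with constant coefficients. By \eqref{prod}, $\|[\cS]\|_{H^{\sigma-3/2}}\le Cd$. Since $\sigma-\frac32>-1$, Proposition~\ref{prp.ell}(2) applies for $t$ near $t_0$. With \eqref{A} it gives
$$\|[\gamma,N,b]\|_{H^{\sigma+1/2}(B_{3R})}+\|[A]\|_{H^{\sigma-1/2}(B_{3R})}\le Cd.$$
Write the first two equations of \eqref{Y} as $\rd_tY=\tilde{\mathsf C}^l\rd_lY+\tilde{\mathsf B}Y$. Then $[Y]$ solves the same system with the source
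$$[\tilde{\mathsf C}^l]\rd_lY'+[\tilde{\mathsf B}]Y'\in H^{\sigma+1/2}\cdot H^{\sigma-1}+H^{\sigma-1/2}\cdot H^\sigma\subset H^{-1/2},$$
whose norm is at most $Cd$. Multiplying $[\dot\psi]$ by $e^{-\gamma}$ makes the system Hermitian. As in Lemma~\ref{lm.eq}, and because $w=0$, its coefficients satisfy the hypothesis of \eqref{L2} with $r=\sigma+\frac12$. Using \eqref{L2} in $H^{-1/2}$ and \eqref{r3}, we get $d(t)\le C\int_{t_0}^td$. Thus $d=0$, and the metrics and connections agree.

It remains to recover $U$. We have $\rd_l\theta=-2\operatorname{Im}(e^{-i\theta}\psi_l)-A_l$. Hence $|\nabla[\theta]|\le2|\psi|\,|[\theta]|$, and $[\theta]$ vanishes outside a ball. Gr\"onwall's inequality on almost every line gives $[\theta]=0$. So the forms $\Psi^0$ agree, and $U=U'$.
\end{proof}

\begin{proof}[Continuous dependence]
Take a convergent sequence of data. By the compactness argument above and uniqueness, the solutions converge in $C_t(H^{s'}\times H^{s'-1})$ for all $s'<s$. By Lemma~\ref{lm.eq}, \eqref{L2} applies to \eqref{dirac} with $r=\sigma+\frac12$, uniformly in $n$.

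Split $\Phi_n(0)$ at a large frequency $\Lambda$ and evolve the two pieces by this linear system. The first piece stays bounded in $H^{\sigma+1/2}$. The second stays small in $H^\sigma$, uniformly in $n$. So $\Phi_n\to\Phi$ in $C_tH^\sigma$. Convergence of $(U_n,\dot U_n)$ follows by multiplying by the factors in Lemma~\ref{lm.eq}.
\end{proof}

\begin{proof}[The blow-up criterion]
Suppose that $T_*<\infty$ and that the norm in (3) is bounded. We show that $m$ and the support stay bounded. Parts (1) and (2) then extend the solution beyond $T_*$, which is a contradiction.

Fix a time at which the support lies in $B_\Lambda$, with $\Lambda\ge2$. The constants below do not depend on this time or on $\Lambda$. Recall that $\gamma=\gamma_\infty-G*\mathcal E$, where $\mathcal E\ge0$ and $\int\mathcal E=2\pi\alpha$, and that $\alpha$ and $\gamma_\infty$ are conserved.

\textbf{The conformal factor.} Let $\mathsf k=e^{-\gamma}|h|$, so that $\|\mathsf k\|_{L^2}^2\le2\pi$. Outside $B_\Lambda$, $h$ is holomorphic and $\mathcal E=\mathsf k^2$. There $\log(|x|^{2-\alpha}\mathsf k)$ is subharmonic and bounded above near infinity. The mean value inequality gives $\mathsf k\le C/\Lambda$ on $|x|=2\Lambda$. The maximum principle then gives
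$$\mathcal E\le C\Lambda^{-2}(|x|/\Lambda)^{2\alpha-4}\quad\text{for }|x|\ge2\Lambda.$$
Inserting this in $G*\mathcal E$ yields $e^{-\gamma}\le C(\Lambda+|x|)^\alpha$ and $|m|\le C\log\Lambda$.

\textbf{The lapse.} We have $\Delta\log N+|\nabla\log N|^2=V\le2\mathcal E$. Integrating gives $\|\nabla\log N\|_{L^2}^2\le4\pi$. Jensen's inequality gives $\int\zeta\log N\le0$, so the mean of $\log N$ over $B_\ell$ is at most $C\sqrt{\log\ell}$ for $\ell\ge2$. By Trudinger's inequality and the subharmonicity of $N$, we get $N\le C_\nu\la x\ra^\nu$ for every $\nu>0$. Fix $\nu<(1-\alpha)/3$. Then $c\le C(\Lambda+|x|)^{\alpha+\nu}$.

\textbf{The shift.} We have $|\dzb b|=c\,\mathsf k$. Also $\|h\|_{L^6}\ls\|\mathsf j\|_{L^{3/2}}\le C$, so $\|\mathsf k\|_{L^6(B_{4\Lambda})}\le C\Lambda$. By interpolation, $\|\mathsf k\|_{L^p(B_{4\Lambda})}\le C\Lambda^\nu$ for some $p>2$ with $1-2/p\le\nu$. Now
$$b(z)=\frac1\pi\iint\zeta(z')\Big(\frac1{z-y}-\frac1{z'-y}\Big)\dzb b(y)\,dz'\,dy.$$
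Let $|z|\le2\Lambda$. Use the $L^p$ bound on $|y|\le4\Lambda$. On the complement the kernel is $O(\Lambda|y|^{-2})$, and we use the $L^2$ bound. This gives $|b(z)|\le C\Lambda^{\alpha+3\nu}$.

Thus $|\beta|+c\le C\Lambda$ on $B_{2\Lambda}$. By finite speed of propagation for \eqref{dirac}, the radius of the support needs a time at least $1/C$ to double. It therefore stays bounded on $[0,T_*)$, and so does $m$.
\end{proof}

\appendix

\section{Weighted spaces}\label{app.w}

The following is a variant of McOwen's theorem \cite{Mc1}.

\begin{lm}\label{lm.w}
Let $r>-1$ and $0<\eta<1$.
\begin{enumerate}
\item The map $y\mapsto(\Delta y,\int\zeta y)$ is an isomorphism from $X^r$ to $\cO^r_{-2-\eta}\times\R$. The function $y-G*\Delta y$ equals the constant term of $y$.
\item The map $b\mapsto(\dzb b,\int\zeta b)$ is an isomorphism from $\cO^{r+2}_{1-\eta}$ to $\cO^{r+1}_{-\eta}\times\mathbb C$.
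\item If $f\in H^r$ is supported in $\bar B_R$ and $\int f=0$, then $\dzb h=f$ has a unique decaying solution, and $\|h\|_{\cO^{r+1}_{-2}}\le C(R)\|f\|_{H^r}$.
\end{enumerate}
\end{lm}

\begin{proof}
Uniqueness is Liouville's theorem. For existence, split the source into dyadic pieces at $|x'|\sim\Lambda$, and estimate the potential on $|x|\sim\Lambda'$. Pieces with $\Lambda\sim\Lambda'$ are handled by rescaling and local elliptic estimates. For the other pieces the kernel is smooth, and the bounds below also hold for all rescaled derivatives.

In (1), subtract $\frac1{2\pi}(\int f)\log|x|$ from $G*f$, which leaves the kernel $\frac1{2\pi}\log(|x-x'|/|x|)$. A piece contributes $O(\Lambda^{1-\eta}/\Lambda')$ if $\Lambda\ll\Lambda'$, and $O(\Lambda^{-\eta}\log(\Lambda/\Lambda'))$ if $\Lambda\gg\Lambda'$. The sum is $O(\Lambda'^{-\eta})$.

In (2), use the kernel $\frac1\pi(\frac1{z-z'}+\frac1{z'})$, dropping the second term for the innermost piece. The two contributions are $O(\Lambda^{1-\eta})$ and $O(\Lambda'\Lambda^{-\eta})$. The sum is $O(\Lambda'^{1-\eta})$.

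In (3), expand the Cauchy kernel at infinity. The term of order $1/z$ vanishes because $\int f=0$.
\end{proof}

\section{Proof of Proposition~\ref{prp.conc}}\label{app.c}

By Bernstein's inequality we may assume that $\lambda$ is large. Put
$$\mathsf L(t)=\|\nabla(\beta,c)(t)\|_{L^\infty},\qquad\mathcal N=\|u\|_{L^\infty L^2}+\|\mathsf F\|_{L^1L^2},\qquad\delta=\lambda^{-1/3},\qquad\rho=\delta^2.$$
Implicit constants depend only on $K$.

\textbf{Step 1: reduction to a scalar equation.} Apply the multipliers $\frac12(1\pm\mathsf e^l\xi_l/|\xi|)$, cut off smoothly to $|\xi|\sim\lambda$. Their commutators with $\beta$ and $c$ have norm $O(\mathsf L/\lambda)$ on $L^2$. So, after increasing $\mathcal N$ by a constant factor, we may assume that $u$ is scalar and
$$\rd_tu+i\mathfrak a(t,x,D)u=\mathsf F,\qquad\mathfrak a=-\beta\cdot\xi\mp c|\xi|.$$

\textbf{Step 2: subdivision of time.} Fix a small $\ep_0=\ep_0(K)$. Divide $[0,T]$ into $O(\delta^{-1})$ intervals $I$ with $|I|\le\delta$ and $\int_I\mathsf L\le\ep_0\delta$. It is enough to prove that
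\begin{equation}\label{goal}
\int_I\sup_{x,\ \ell\le\rho}\frac1\ell\|u(t)\|_{L^2(B(x,\ell))}^2dt\ls\lambda^{1/3}\log\lambda\ \mathcal N^2.
\end{equation}
Indeed, radii $\ell\ge\rho$ contribute at most $|I|\rho^{-1}\mathcal N^2\le\lambda^{1/3}\mathcal N^2$.

Mollify $\beta$ and $c$ in $x$ at scale $\rho$. This changes $\mathsf F$ in $L^1(I;L^2)$ by $O(\rho\lambda\delta\mathcal N)=O(\mathcal N)$. We now have $|\nabla^\nu(\beta,c)|\ls_\nu\rho^{1-\nu}\mathsf L$ for $\nu\ge1$.

\textbf{Step 3: transport in phase space.} Take a Schwartz function $\varphi$ with $\|\varphi\|_{L^2}=(2\pi)^{-1}$ and $\hat\varphi$ supported in the unit ball. Define
$$\varphi_{x,\xi}(y)=\rho^{-1}e^{i\xi\cdot(y-x)}\varphi\Big(\frac{y-x}\rho\Big),\qquad\mathcal Tu(x,\xi)=(u,\varphi_{x,\xi})_{L^2}.$$
Then $\mathcal T$ is an isometry into $L^2(\R^4)$, we have $u=\iint\mathcal Tu\,\varphi_{x,\xi}\,dx\,d\xi$, and $\mathcal Tu$ is supported in $|\xi|\sim\lambda$.

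The transform remains bounded on $L^2$ if $\varphi$ is replaced by windows that depend on $(x,\xi)$ and range over a bounded set of Schwartz functions. This follows from Schur's test, since two such packets have inner product $O(\la(x-x')/\rho\ra^{-3}\la\rho(\xi-\xi')\ra^{-3})$.

The symbol $\mathfrak a$ is a sum of terms $a(y)\mathfrak n(\xi)$, with $\mathfrak n$ homogeneous of degree one. For such a term,
$$\mathcal T(a\,\mathfrak n(D)u)=(\mathfrak n(D)u,\ a\varphi_{x,\xi}).$$
Expand $a$ to first order at $x$. The remainder times $\varphi_{x,\xi}$ is $\rho\mathsf L$ times a packet with a bounded window. It contributes $O(\rho\lambda\mathsf L\|u\|_{L^2})$ in $L^2(\R^4)$.

In the two remaining terms, move $\mathfrak n(D)$ onto the packet, whose frequencies lie within $\rho^{-1}$ of $\xi$. In the term containing $a(x)$, expand $\mathfrak n$ at $\xi$ to first order. The error is $O(\lambda^{-1}\rho^{-2}\|u\|_{L^2})$. In the term containing $\nabla a(x)$, replace $\mathfrak n(D)$ by $\mathfrak n(\xi)$. The error is $O(\mathsf L\|u\|_{L^2})$.

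Since $\rho\lambda=\lambda^{-1}\rho^{-2}=\delta^{-1}$, all the errors are $O(\mathcal N)$ in $L^1(I;L^2)$. Up to these errors,
$$\mathcal T(\mathfrak a(t,y,D)u)=\big(u,\ (\mathfrak a+\mathfrak a_x\cdot(y-x)+\mathfrak a_\xi\cdot(D_y-\xi))\varphi_{x,\xi}\big),$$
with $\mathfrak a$ and its derivatives evaluated at $(t,x,\xi)$. Now use $(y-x)\varphi_{x,\xi}=-i\rd_\xi\varphi_{x,\xi}$, $D_y\varphi_{x,\xi}=i\rd_x\varphi_{x,\xi}$ and $\mathfrak a=\xi\cdot\mathfrak a_\xi$. We obtain
$$\big\|(\rd_t+\mathfrak a_\xi\cdot\rd_x-\mathfrak a_x\cdot\rd_\xi)\mathcal Tu\big\|_{L^1(I;L^2)}\ls\mathcal N.$$
Let $\Xi_t$ be the Hamiltonian flow of $\mathfrak a$, starting at the left endpoint of $I$. It preserves volume. Integrating along it gives a function $\mathsf b$ such that
\begin{equation}\label{major}
|\mathcal Tu(t,\Xi_t(x,\xi))|\le\mathsf b(x,\xi)\quad\text{for }t\in I,\qquad\|\mathsf b\|_{L^2}\ls\mathcal N.
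\end{equation}

\textbf{Step 4: the mass in a small ball.} Write $\xi=\mu\omega$ with $\omega\in\mathbb S^1$, and set
$$\mathsf w(t,x,\omega)^2=\int|\mathcal Tu(t,x,\mu\omega)|^2\mu\,d\mu,\qquad\mathsf w_0(x,\omega)^2=\int\mathsf b(x,\mu\omega)^2\mu\,d\mu.$$
The flow commutes with dilations in $\xi$ and changes $|\xi|$ by a bounded factor. It therefore induces a flow $\mathsf z\mapsto(x_t(\mathsf z),\omega_t(\mathsf z))$ on $\R^2\times\mathbb S^1$ whose Jacobian is comparable to $1$. By \eqref{major}, $\mathsf w(t,x_t(\mathsf z),\omega_t(\mathsf z))\ls\mathsf w_0(\mathsf z)$.

For fixed $(x,\omega)$, the integral $\int\mathcal Tu(t,x,\mu\omega)e^{i\mu\omega\cdot(y-x)}\mu\,d\mu$ depends on $y$ only through $\omega\cdot y$. By Plancherel's theorem in one variable, its $L^2$ norm on a ball of radius $\ell$ is $O(\ell^{1/2}\lambda^{1/2}\mathsf w)$. The inversion formula and Minkowski's inequality give, for $\ell\le\rho$,
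\begin{equation}\label{ball}
\ell^{-1/2}\|u(t)\|_{L^2(B(y,\ell))}\ls\frac{\lambda^{1/2}}\rho\int\Big\la\frac{y-x_t(\mathsf z)}\rho\Big\ra^{-3}\mathsf w_0(\mathsf z)\,d\mathsf z.
\end{equation}

\textbf{Step 5: separation of rays.} Take two rays that pass through the same point at time $t'\in I$. Let $\mathsf X$ and $\Omega$ be the differences of their positions and directions. Hamilton's equations give
$$|\dot{\mathsf X}\pm c\,\Omega|\ls\mathsf L|\mathsf X|,\qquad|\dot\Omega|\ls\mathsf L|\Omega|+\rho^{-1}\mathsf L|\mathsf X|,$$
where $c$ is evaluated on the first ray. Hence $|\mathsf X(t)|\ls|t-t'|\sup_I|\Omega|$. Since $\rho=\delta^2$, it follows that
$$|\Omega(t)-\Omega(t')|\ls\ep_0\delta(1+\delta/\rho)\sup_I|\Omega|\ls\ep_0\sup_I|\Omega|.$$
For small $\ep_0$ this yields $\mathsf X(t)=\mp\big(\int_{t'}^tc\big)\Omega(t')+O(\ep_0|t-t'|\,|\Omega(t')|)$. Therefore
\begin{equation}\label{sep}
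|\mathsf X(t)|\gtrsim|t-t'|\,|\Omega(t')|.
\end{equation}

\textbf{Step 6: conclusion.} Let $y(t)$ be any measurable path. Let $\mathcal R\mathsf w_0(t)$ be the integral in \eqref{ball} with $y=y(t)$. The operator $\mathcal R\mathcal R^*$ on $L^2(I)$ has kernel
$$\int\Big\la\frac{y(t)-x_t(\mathsf z)}\rho\Big\ra^{-3}\Big\la\frac{y(t')-x_{t'}(\mathsf z)}\rho\Big\ra^{-3}d\mathsf z.$$
Change variables to $(x_{t'},\omega_{t'})$. For fixed $x_{t'}$, let $\omega_*$ be a direction that minimizes $|y(t)-x_t|$. By \eqref{sep}, $|y(t)-x_t|\gtrsim|t-t'|\,|\omega_{t'}-\omega_*|$. Integrating in $\omega_{t'}$ and then in $x_{t'}$ bounds the kernel by $C\rho^2\min(1,\rho/|t-t'|)$.

Schur's test gives $\|\mathcal R\|^2\ls\rho^3\log\lambda$, uniformly in the path. By \eqref{ball}, the left side of \eqref{goal} is thus at most
$$C\lambda\rho^{-2}\cdot\rho^3\log\lambda\ \mathcal N^2=C\lambda^{1/3}\log\lambda\ \mathcal N^2.$$
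This proves \eqref{goal}, and the proposition follows by summing over the intervals. \qed

\begin{thebibliography}{99}
\bibitem{AS} M. Aizenman and B. Simon, \emph{Brownian motion and Harnack inequality for Schr\"odinger operators}, Comm. Pure Appl. Math. 35 (1982).
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{Cubic quasilinear wave equation and bilinear estimates}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique (2000--2001).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{CBM} Y. Choquet-Bruhat and V. Moncrief, \emph{Existence theorem for solutions of Einstein's equations with 1 parameter spacelike isometry groups}, Proc. Sympos. Pure Math. 59 (1996).
\bibitem{Hu} C. Huneau, \emph{Constraint equations for $3+1$ vacuum Einstein equations with a translational space-like Killing field in the asymptotically flat case}, arXiv:1302.1473; part II, arXiv:1410.6061.
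\bibitem{HL} C. Huneau and J. Luk, \emph{Einstein equations under polarized $\mathbb U(1)$ symmetry in an elliptic gauge}, Comm. Math. Phys. 361 (2018); arXiv:1706.09499.
\bibitem{HL2} C. Huneau and J. Luk, \emph{High-frequency backreaction for the Einstein equations under $\mathbb U(1)$ symmetry: from Einstein--dust to Einstein--Vlasov}, arXiv:2506.21779.
\bibitem{KW} J. Kazdan and F. Warner, \emph{Curvature functions for compact 2-manifolds}, Ann. of Math. 99 (1974).
\bibitem{KT} S. Klainerman and D. Tataru, \emph{On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$}, J. Amer. Math. Soc. 12 (1999).
\bibitem{KST} H. Koch, H. Smith and D. Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, arXiv:1207.2417.
\bibitem{Kr} J. Krieger, \emph{Global regularity of wave maps from $\R^{2+1}$ to $H^2$. Small energy}, Comm. Math. Phys. 250 (2004).
\bibitem{LV} J. Luk and M. Van de Moortel, \emph{Nonlinear interaction of three impulsive gravitational waves I: main result and the geometric estimates}, arXiv:2101.08353.
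\bibitem{Mc1} R. McOwen, \emph{The behavior of the Laplacian on weighted Sobolev spaces}, Comm. Pure Appl. Math. 32 (1979).
\bibitem{Mc2} R. McOwen, \emph{Conformal metrics in $\R^2$ with prescribed Gaussian curvature and positive total curvature}, Indiana Univ. Math. J. 34 (1985).
\bibitem{Mo} V. Moncrief, \emph{Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups}, Ann. Physics 167 (1986).
\bibitem{SS} J. Shatah and M. Struwe, \emph{The Cauchy problem for wave maps}, Int. Math. Res. Not. (2002).
\bibitem{Sm} H. Smith, \emph{Spectral cluster estimates for $C^{1,1}$ coefficients}, Amer. J. Math. 128 (2006).
\bibitem{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005).
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).
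\bibitem{To} A. Touati, \emph{Einstein vacuum equations with $\mathbb U(1)$ symmetry in an elliptic gauge: local well-posedness and blow-up criterium}, arXiv:2101.09093.
\end{thebibliography}

\end{document}
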